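\documentclass{amsart}

\usepackage{amssymb}
\usepackage{bbm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\1}{\mathbbm 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Non-reversible local dynamics and critical slowing down}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
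A Markov process with a given invariant distribution is determined by its reversible part and its vorticity matrix. We describe all finite range vorticity matrices of the Ising model, the Potts model and other non-degenerate nearest neighbour models on tori of dimension at least three. Each is a sum of vorticity matrices that act inside boxes of bounded size. No symmetry is required of the model or of the dynamics.

As a consequence, every finite range dynamics that preserves the Gibbs distribution, with bounded rates and with single site rates bounded below, has the relaxation time of Glauber dynamics up to a factor independent of the volume. The same is true of the asymptotic variance of every observable. Giving up detailed balance therefore cannot change the dynamic critical exponent. We prove this also for the planar Ising model, for dynamics that are invariant under translations, inversion and spin flip.
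\end{abstract}

\maketitle

Keywords and keyphrases: Markov Chain Monte Carlo; non-reversible Markov processes; vorticity; Ising model; critical slowing down; sector condition; transfer matrix

\section{Introduction}

Glauber dynamics is the basic Markov chain Monte Carlo method for lattice spin systems. At a continuous phase transition it becomes slow. On a torus of side $L$, with every spin updated at unit rate, its relaxation time is expected to grow like $L^z$, where $z$ is the \emph{dynamic critical exponent}. For the critical Ising model, lower bounds of this form are known \cite{LubetzkySly,Masaoka}. Their proofs rely on detailed balance.

Detailed balance is not needed for sampling, and among chains with a given reversible part the reversible one has the largest asymptotic variance \cite{Sun,ChenHwang}. Non-reversible updates have been tried on spin models with some success \cite{SuwaTodo,Turitsyn,FernandesWeigel}. In other settings they reduce the mixing time to about its square root \cite{DHN,CLP}, and the general theory of non-reversible relaxation \cite{Chatterjee,EberleLoerler} leaves room for gains of this order. This raises the question whether a local dynamics that preserves the Gibbs distribution, but is not reversible, can have a smaller exponent $z$. Renormalization group arguments suggest that it cannot \cite{Grinstein}. To our knowledge this has not been proved in any dimension $d\ge2$.

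A local dynamics can preserve a distribution in two ways. It may be made of short cycles in configuration space, each balanced by itself. It then satisfies a sector condition, by an argument of Varadhan \cite{Varadhan,KLO}, and little can be gained. Alternatively the imbalances created at different sites may cancel only when summed over the whole lattice, as in the directed planar Ising dynamics of K\"unsch \cite{Kunsch}; see also \cite{GodrecheBray}. De Carlo and Gabrielli \cite{DeCarloGabrielli} discuss both types, and conjecture that global cycles give faster convergence. Godr\`eche \cite{Godreche} found that on the cubic lattice there are no irreversible Gibbsian rates within a class of nearest neighbour single flip rules. Irreversible rules of longer range do exist, and we know of no earlier result that restricts them.

In this paper we show that in dimension $d\ge3$ the second type never occurs, whatever the range. Our starting point is the idea behind the non-reversible Metropolis-Hastings (NRMH) algorithm of Bierkens \cite{Bierkens}: treat the \emph{vorticity matrix} $\Gamma$ as the primary object, so that invariance becomes the linear condition $\Gamma\1=0$. Unlike jump rates, vorticity has no sign constraint and can be regrouped freely. In Section~\ref{sec:vorticity} we show that it can be regrouped into balanced local pieces unless the transfer matrices of the model have a local conserved quantity, and that for $d\ge3$ they have none. The result is Theorem~\ref{thm:decomposition}.

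The consequences are drawn in Section~\ref{sec:limits}. If single site moves have rates bounded below, then the relaxation time and all asymptotic variances agree with those of Glauber dynamics up to constant factors, at every temperature and uniformly in $L$. This answers the question above in the negative for such dynamics. In the plane, conserved quantities do exist. In Section~\ref{sec:planar} we show that symmetric dynamics of the Ising model cannot make use of them, so that the same conclusions hold. The cases that remain open are listed in Section~\ref{sec:discussion}.

\subsection{Notation}
We write $A'$ for the transpose of $A$ and $\1$ for the vector of ones. A matrix is \emph{scalar} if it is a multiple of the identity $I$. The inner product of $L^2(\pi)$ is $(\cdot,\cdot)_\pi$, with norm $\|\cdot\|$. Distances on a torus are taken in the supremum norm, $B(x,r)$ is the box of radius $r$ around $x$, and $e_1,\dots,e_d$ are the unit vectors. A matrix indexed by spin configurations \emph{acts on} a set $U$ of sites if it is the tensor product of a matrix on $U$ with the identity on the other sites.

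\section{The vorticity of a local dynamics}
\label{sec:vorticity}

The models and dynamics are defined in Section~\ref{sec:setting}. After some preparation in Sections~\ref{sec:flows} and~\ref{sec:transfer}, the vorticity is decomposed in Section~\ref{sec:decomposition}.

\subsection{Gibbs distributions and local dynamics}
\label{sec:setting}
Let $d\ge2$, $L\ge3$ and $\T=(\Z/L\Z)^d$. Let $S$ be a set of $q\ge2$ spin values and $\Omega=S^{\T}$. The target distribution is
\[
\pi(\eta)\propto\prod_{x\in\T}u_x(\eta_x)\prod_{\{x,y\}}w_{xy}(\eta_x,\eta_y),
\]
where the second product runs over nearest neighbour bonds. We view $w_{xy}$ as a $q\times q$ matrix, and assume that for some $\kappa\in(0,1)$,
\begin{equation}\label{eq:weights}
\kappa\le u_x\le\kappa^{-1},\qquad \kappa\le w_{xy}\le\kappa^{-1}\ \text{ entrywise},\qquad |\det w_{xy}|\ge\kappa .
\end{equation}
This covers the Ising and Potts models at every finite non-zero coupling. It also covers inhomogeneous versions, with bounded fields and with bounded couplings of either sign that stay away from zero.

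For $B\subset\T$, let $\pi_B$ be the Markov kernel that resamples the spins in $B$ from their conditional distribution. \emph{Glauber dynamics} has generator $G_0=\sum_x(\pi_{\{x\}}-I)$ and Dirichlet form
\[
\cE(f)=\sum_{x\in\T}\|f-\pi_{\{x\}}f\|^2 .
\]
Its spectral gap is denoted by $\lambda$.

\begin{definition}
A \emph{local dynamics} of range $R$ is a Markov generator $G=\sum_{x\in\T}G_x$ on $\Omega$ with $\pi'G=0$, where each $G_x$ is a generator with the following properties. It changes only spins in $B(x,R)$. Its jump rates are at most $\kappa^{-1}$, and depend only on the spins in $B(x,R)$ before and after the jump.
\end{definition}

The individual terms $G_x$ need not preserve $\pi$, and need not be translates of each other. From now on a quantity is called \emph{bounded} if it is at most a constant depending only on $d,q,R,\kappa$, and $L$ is \emph{large} if it exceeds a suitable constant of this kind. The letter $C$ stands for bounded positive constants.

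\subsection{Local flows}
\label{sec:flows}
As in \cite{Bierkens}, a \emph{vorticity matrix} is a skew-symmetric matrix $\Gamma$ with $\Gamma\1=0$. The vorticity of $G$ is
\[
\Gamma=\diag(\pi)G-G'\diag(\pi),
\]
and the condition $\Gamma\1=0$ is equivalent to $\pi'G=0$.

\begin{definition}
An \emph{$(x,r)$-flow} is a skew-symmetric matrix $\Theta$ on $\Omega$ such that $\Theta(\eta,\xi)=0$ unless $\eta$ and $\xi$ agree outside $B(x,r)$, and such that for these pairs $\Theta(\eta,\xi)/\pi(\eta)$ depends only on the restrictions of $\eta$ and $\xi$ to $B(x,r)$. Its \emph{size} is $\max|\Theta(\eta,\xi)|/\pi(\eta)$, and its \emph{divergence} is the function $\dv\Theta=(\Theta\1)/\pi$.

A \emph{balanced family} of radius $r$ consists of an $(x,r)$-flow $\Gamma_x$ for each $x\in\T$, such that $\sum_x\Gamma_x$ is a vorticity matrix.
\end{definition}

The matrices $\Gamma_x=\diag(\pi)G_x-G_x'\diag(\pi)$ form a balanced family of radius $R+1$ and bounded size, with sum $\Gamma$. Our aim is to replace it by a family in which every member has zero divergence.

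\begin{lemma}\label{lem:flows}
Let $B=B(x,r)$.
\begin{itemize}
\item[(i)] The divergence $f$ of an $(x,r)$-flow depends only on the spins in $B$, and $\pi_Bf=0$.
\item[(ii)] Every $f$ with these two properties is the divergence of an $(x,r+1)$-flow of size at most $2\|f\|_\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), sum $\Theta(\eta,\xi)$ over all pairs with a given configuration outside $B$, and use skew-symmetry. For (ii), take $\Theta(\eta,\xi)=\pi(\eta)\pi_B(\eta,\xi)\,(f(\eta)-f(\xi))$. This is skew-symmetric because $\pi_B$ is reversible, and $\dv\Theta=f-\pi_Bf=f$.
\end{proof}

\subsection{Transfer matrices}
\label{sec:transfer}
We single out the first coordinate; the others can be treated in the same way. The \emph{layers} $\Lambda_t=\{x:x_1=t\}$ are all identified with $(\Z/L\Z)^{d-1}$, and the matrices below are indexed by layer configurations $\sigma$. Let $D_t$ be the diagonal matrix whose entries are the product of all site and bond weights inside $\Lambda_t$. Let $M_t$ be the tensor product of the matrices $w_{x,x+e_1}$, $x\in\Lambda_t$. Put
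\[
T_t=D_t^{1/2}M_tD_{t+1}^{1/2},\qquad T_{s,t}=T_sT_{s+1}\cdots T_{t-1},\qquad T_{t,s}=T_{s,t}^{-1}\qquad(s\le t).
\]
The inverses exist by \eqref{eq:weights}.

Let $f$ depend only on the layers $s,\dots,s'$, where $0<s'-s<L$, and let $s\le t\le s'$. Define
\[
[f]_{s,s'}(\sigma_s,\sigma_{s'})=\sum_{\sigma_{s+1},\dots,\sigma_{s'-1}}f(\sigma_s,\dots,\sigma_{s'})\prod_{k=s}^{s'-1}T_k(\sigma_k,\sigma_{k+1}),
\qquad
\Phi_t(f)=T_{t,s}\,[f]_{s,s'}\,T_{s',t}.
\]
If $f=\prod_kf_k(\sigma_k)$, and $f_k$ is regarded as a diagonal matrix, then
\begin{equation}\label{eq:product}
\Phi_t(f)=\prod_{k=s}^{s'}T_{t,k}\,f_k\,T_{k,t},
\end{equation}
with the factors ordered by increasing $k$. Such products span all functions. Hence $\Phi_t(f)$ does not change when the interval $[s,s']$ is enlarged, $\Phi_t(1)=I$, and
\begin{equation}\label{eq:shift}
\Phi_{t+1}(f)=T_t^{-1}\Phi_t(f)T_t .
\end{equation}
In the opposite direction, to a matrix $Q$ we associate the function of the layers $t$ and $t+1$ given by
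\[
\Psi_t(Q)(\sigma_t,\sigma_{t+1})=\frac{(QT_t)(\sigma_t,\sigma_{t+1})}{T_t(\sigma_t,\sigma_{t+1})}.
\]
Directly from the definitions, $\Psi_t(I)=1$ and $\Phi_t(\Psi_t(Q))=Q$.

\begin{lemma}\label{lem:transfer}
Let $r\ge1$ be bounded and $L$ large. Let $x\in\Lambda_t$, and let $f$ depend only on the spins in $B(x,r)$.
\begin{itemize}
\item[(i)] $\Phi_t(f)$ acts on the sites within distance $2r$ of $x$. The function $\Psi_t(\Phi_t(f))$ depends only on $B(x,2r+1)$ and is at most $C\|f\|_\infty$ in absolute value.
\item[(ii)] If $\pi_{B(x,r)}f=0$, then $\Phi_t(f)=0$.
\item[(iii)] If $\Phi_t(f)=0$, then $\pi_{B(x,3r)}f=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Expand $f$ into a bounded number of products. Conjugation by $M_k^{\pm1}$ does not change the set on which a matrix acts. Conjugation by a power of $D_k$ enlarges it by at most one step, and $f_k$ commutes with $D_k$. So the $k$-th factor in \eqref{eq:product} acts within distance $r+|k-t|\le2r$ of $x$. Only a bounded number of weights enter each conjugation, and the inverses $w_{xy}^{-1}$ have bounded entries by \eqref{eq:weights}. Thus $\Phi_t(f)$ has entries at most $C\|f\|_\infty$. Finally, $\Psi_t(Q)$ is the sum over $\sigma$ of $Q(\sigma_t,\sigma)\,T_t(\sigma,\sigma_{t+1})/T_t(\sigma_t,\sigma_{t+1})$. In this ratio all weights cancel except those touching a site where $\sigma\ne\sigma_t$.

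(ii) Let $g$ depend only on the layers $t-r,\dots,t+r$. Up to a positive factor in each entry, $[g]_{t-r-1,t+r+1}$ is the conditional expectation of $g$ given all other layers. So $\Phi_t(g)=0$ if and only if this conditional expectation vanishes. For $g=f$ it vanishes, by the tower property.

(iii) Let $F$ be a product of single site functions of the spins outside $B(x,3r)$. Write $F=F^{\mathrm{in}}F^{\mathrm{out}}$, where $F^{\mathrm{in}}$ collects the factors in the layers $t-r,\dots,t+r$. By the argument in (i), the factors of $\Phi_t(F^{\mathrm{in}})$ in \eqref{eq:product} act on sites at distance more than $2r$ from $x$. They therefore commute with the factors coming from $f$, and $\Phi_t(fF^{\mathrm{in}})=\Phi_t(f)\Phi_t(F^{\mathrm{in}})=0$. By the equivalence in (ii), $(f,F)_\pi=0$. Since these $F$ span all functions of the spins outside $B(x,3r)$, the claim follows.
\end{proof}

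\subsection{Decomposition into local vorticity matrices}
\label{sec:decomposition}
Every function on $\Omega$ has a unique expansion $f=\sum_{U\subset\T}f_U$, where $f_U$ depends only on the spins in $U$ and sums to zero over each of them. Let $(\Gamma_x)$ be a balanced family of bounded radius $r\ge1$, and let $L$ be large. Put $a_x=\dv\Gamma_x$ and
\[
A_t=\sum_{x\in\Lambda_t}a_x,\qquad
h_y=\sum_{k=0}^{2r}\ \sum_{\emptyset\ne U\subset B(y,r)}(a_{y-ke_1})_U,\qquad
H_t=\sum_{y\in\Lambda_t}h_y,\qquad Q_t=\Phi_t(H_t).
\]
We call $(Q_t)$ the \emph{flux} of the family in direction $1$. By Lemma~\ref{lem:transfer}\,(i), $Q_t$ is a sum of matrices acting on sets of diameter at most $4r$. The next lemma says that the flux is conserved.

\begin{lemma}\label{lem:flux}
The function $H_t-H_{t-1}-A_t$ is constant, and $Q_{t+1}-T_t^{-1}Q_tT_t$ is scalar.
\end{lemma}

\begin{proof}
Fix a non-empty set $U$ contained in some box of radius $r$. The values $t$ for which the first coordinate of every site of $U$ is within $r$ of $t$ form an arc $[t_0,t_1]$, with $t_1-t_0\le2r$. For $t$ outside this arc, $(A_t)_U=(H_t)_U=0$. For $t$ inside it,
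\begin{equation}\label{eq:partialsums}
(H_t)_U=\sum_{s=t_0}^{t}(A_s)_U .
\end{equation}
This vanishes at $t=t_1$, because $\sum_xa_x=0$. Hence $(H_t-H_{t-1})_U=(A_t)_U$ for all $t$, which is the first claim. By Lemmas~\ref{lem:flows}\,(i) and~\ref{lem:transfer}\,(ii) we have $\Phi_{t+1}(A_{t+1})=0$. So $Q_{t+1}-\Phi_{t+1}(H_t)$ is scalar, and \eqref{eq:shift} gives the second claim.
\end{proof}

If the flux is scalar, vorticity can be passed between neighbouring layers until each layer is balanced by itself.

\begin{lemma}\label{lem:splitting}
Suppose that $(\Gamma_x)$ has bounded size and that every $Q_t$ is scalar. Then there is a family $(\widetilde\Gamma_x)$ of radius $6r+5$ and bounded size, with the same sum, such that $\sum_{x\in\Lambda_t}\widetilde\Gamma_x$ is a vorticity matrix for every $t$. Moreover $\widetilde\Gamma_x=0$ if $\Gamma_{x-ke_1}=0$ for all $k$.
\end{lemma}

\begin{proof}
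Write $Q_t=c_tI$. For $y\in\Lambda_t$ put $n_y=h_y-\Psi_t(\Phi_t(h_y))$. By Lemma~\ref{lem:transfer}\,(i), $n_y$ is bounded and depends only on $B(y,2r+1)$. Also $\Phi_t(n_y)=0$, so $\pi_{B(y,6r+3)}n_y=0$ by Lemma~\ref{lem:transfer}\,(iii). Let $\Theta_y$ be the $(y,6r+4)$-flow with divergence $n_y$ constructed in Lemma~\ref{lem:flows}\,(ii), and define
\[
\widetilde\Gamma_x=\Gamma_x-\Theta_x+\Theta_{x-e_1}.
\]
The sum over $x$ is unchanged, and the last assertion of the lemma is clear from the definition of $h_y$. Since $\sum_{y\in\Lambda_t}n_y=H_t-\Psi_t(Q_t)=H_t-c_t$, we find
\[
\sum_{x\in\Lambda_t}\dv\widetilde\Gamma_x=A_t-(H_t-c_t)+(H_{t-1}-c_{t-1}).
\]
The right side is constant by Lemma~\ref{lem:flux}. The left side has mean zero under $\pi$. So both vanish.
\end{proof}

It remains to show that the flux is scalar. This is the only step in which the dimension matters. The proof is given in Appendix~\ref{app:rigidity}.

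\begin{proposition}\label{prop:rigidity}
Let $d\ge3$, let $\rho$ be bounded and let $L$ be large. Suppose that each $Q_t$, $t\in\Z/L\Z$, is a sum of matrices acting on sets of diameter at most $\rho$, and that $Q_{t+1}-T_t^{-1}Q_tT_t$ is scalar for all $t$. Then every $Q_t$ is scalar.
\end{proposition}

We can now assemble the main result.

\begin{theorem}\label{thm:decomposition}
Let $d\ge3$ and let $\pi$ satisfy \eqref{eq:weights}. The vorticity of every local dynamics of range $R$ can be written as
\[
\Gamma=\sum_{x\in\T}\Theta_x,\qquad \Theta_x\1=0\quad\text{for every }x,
\]
where $\Theta_x$ is an $(x,r)$-flow of size at most $C$. The constants $r$ and $C$ depend only on $d,q,R,\kappa$.
\end{theorem}

\begin{proof}
If $L$ is not large, then $\Gamma$ itself is a $(0,L)$-flow of bounded radius and size. So let $L$ be large. We claim that for $i=0,\dots,d$ there is a family $(\Gamma_x)$ of bounded radius and size, with sum $\Gamma$, whose restriction to each set $\{x:x_1=t_1,\dots,x_i=t_i\}$ is balanced. Here restriction means that all other members are replaced by zero.

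For $i=0$ this was noted in Section~\ref{sec:flows}. Suppose that it holds for some $i<d$. The flux of each restricted family in direction $i+1$ is scalar, by Lemma~\ref{lem:flux} and Proposition~\ref{prop:rigidity}. Apply Lemma~\ref{lem:splitting} in direction $i+1$ to each of them. By the last assertion of that lemma, each new family is still supported on its own set, so together they prove the claim for $i+1$. The case $i=d$ is the theorem.
\end{proof}

\subsection{General observations}

\begin{remark}
Theorem~\ref{thm:decomposition} gives a recipe for all local dynamics. Let $K$ be a generator that is reversible for $\pi$, and let $\Gamma$ be a vorticity matrix with $\Gamma(\eta,\xi)\ge-\pi(\xi)K(\xi,\eta)$ for $\eta\ne\xi$. In continuous time, the NRMH rule of \cite{Bierkens} reads
\[
\pi(\eta)G(\eta,\xi)=\min\bigl\{\pi(\eta)K(\eta,\xi),\ \Gamma(\eta,\xi)+\pi(\xi)K(\xi,\eta)\bigr\},\qquad\eta\ne\xi,
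\]
and produces a generator with vorticity $\Gamma$. Every $G$ preserving $\pi$ is obtained in this way, with $\pi(\eta)K(\eta,\xi)=\max\{\pi(\eta)G(\eta,\xi),\pi(\xi)G(\xi,\eta)\}$. For $d\ge3$, every local dynamics is therefore NRMH with a vorticity that is chosen separately in each box of bounded size.
\end{remark}

\begin{remark}\label{rem:labels}
The theorem remains true if every site carries an additional label from a fixed finite set, the labels being uniform and independent of each other and of the spins. In the definition of $\Phi_t(f)$ one first averages $f$ over the labels. Lemma~\ref{lem:transfer} is unaffected, because the labels of disjoint sets of sites are averaged independently. The other proofs do not change.
\end{remark}

\section{Limits to the advantages of non-reversibility}
\label{sec:limits}

In this section $d\ge3$ and $G$ is a local dynamics. The dimension enters only through the conclusion of Theorem~\ref{thm:decomposition}. Write $\cE_G(f)=-(f,Gf)_\pi$. We first show that $G$ is controlled by the Dirichlet form of Glauber dynamics. The passage from bounded cycles to such an inequality is the argument of \cite{Varadhan}; see also \cite{KLO}.

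\begin{proposition}\label{prop:sector}
For all $f,g:\Omega\to\R$ we have $|(f,Gg)_\pi|\le C\sqrt{\cE(f)\cE(g)}$.
\end{proposition}

\begin{proof}
Let $B_x=B(x,r)$, with $r\ge R$ as in Theorem~\ref{thm:decomposition}, and put $f^x=f-\pi_{B_x}f$. The conditional distribution of the spins in $B_x$ is within bounded factors of the uniform one. The Efron--Stein inequality for the latter gives $\|f^x\|^2\le C\sum_{y\in B_x}\|f-\pi_{\{y\}}f\|^2$, so that
\begin{equation}\label{eq:block}
\sum_x\|f^x\|^2\le C\,\cE(f).
\end{equation}
A jump of $G_x$ does not change $\pi_{B_x}f$, and changes $\pi$ by a bounded factor. Hence
\[
\cE_G(f)=\tfrac12\sum_x\sum_{\eta\ne\xi}\pi(\eta)G_x(\eta,\xi)\bigl(f^x(\eta)-f^x(\xi)\bigr)^2\le C\sum_x\|f^x\|^2\le C\,\cE(f).
\]
By Cauchy--Schwarz this bounds the symmetric part of $(f,Gg)_\pi$.

The skew-symmetric part is $\frac12f'\Gamma g=\frac12\sum_xf'\Theta_xg$. Since $\Theta_x\1=0$, the matrix $\Theta_x$ annihilates, from either side, every function that does not depend on $B_x$. Also $\sum_\xi|\Theta_x(\eta,\xi)|\le C\pi(\eta)$. Therefore
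\[
|f'\Theta_xg|=|(f^x)'\Theta_xg^x|\le C\|f^x\|\,\|g^x\| .
\]
Summing over $x$ and using \eqref{eq:block} completes the proof.
\end{proof}

For the rest of this section we assume that, for some $\delta>0$,
\begin{equation}\label{eq:elliptic}
\cE_G(f)\ge\delta\,\cE(f)\qquad\text{for all }f.
\end{equation}
If $G(\eta,\xi)+G(\xi,\eta)\ge\varepsilon$ whenever $\eta$ and $\xi$ differ at exactly one site, then \eqref{eq:elliptic} holds with $\delta=\varepsilon/C$. In particular, one of the two directions of each move may be forbidden.

\subsection{Asymptotic variance}
Let $\sigma_G^2(f)=\lim_{t\to\infty}t^{-1}\Var\int_0^tf(\eta(s))\,ds$ for the stationary process with generator $G$. If $f$ has mean zero and $-Gv=f$, then $\sigma_G^2(f)=2(f,v)_\pi=2\cE_G(v)$. The upper bound below is the familiar advantage of non-reversibility, and the lower bound is its limit.

\begin{theorem}\label{thm:variance}
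For every $f:\Omega\to\R$,
\[
\frac{\delta}{C}\,\sigma_{G_0}^2(f)\le\sigma_G^2(f)\le\frac1\delta\,\sigma_{G_0}^2(f).
\]
\end{theorem}

\begin{proof}
Assume that $f$ has mean zero, and let $-Gv=-G_0v_0=f$. By Proposition~\ref{prop:sector},
\[
\cE(v_0)=(v_0,f)_\pi=-(v_0,Gv)_\pi\le C\sqrt{\cE(v_0)\cE(v)} .
\]
Thus $\cE(v_0)\le C^2\cE(v)\le C^2\cE_G(v)/\delta$. In the other direction,
\[
\cE_G(v)=-(v,G_0v_0)_\pi\le\sqrt{\cE(v)\cE(v_0)}\le\sqrt{\cE_G(v)\cE(v_0)/\delta}.\qedhere
\]
\end{proof}

\subsection{Relaxation time and mixing time}
Let $\Pi=\1\pi'$. The \emph{relaxation time} $\trel(G)$ is the first $t$ at which $e^{tG}-\Pi$ has norm at most $1/e$ on $L^2(\pi)$. In particular $\trel(G_0)=1/\lambda$. The \emph{mixing time} $\tmix(G)$ is the first $t$ at which $\bar\Delta(t)=\max_\eta\|e^{tG}(\eta,\cdot)-\pi\|_{\mathrm{TV}}$ is at most $1/4$.

\begin{theorem}\label{thm:relaxation}
We have
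\[
\frac{\delta}{C}\,\trel(G_0)\le\trel(G)\le\frac1\delta\,\trel(G_0),\qquad\qquad \tmix(G)\ge\frac{\delta}{C}\,\trel(G_0).
\]
\end{theorem}

\begin{proof}
For $f$ of mean zero, put $f_s=e^{sG}f$. Then
\[
\frac{d}{ds}\|f_s\|^2=-2\cE_G(f_s)\le-2\delta\,\cE(f_s)\le-2\delta\lambda\|f_s\|^2 .
\]
This gives the upper bound, and also $\int_0^\infty\cE(f_s)\,ds\le\|f\|^2/(2\delta)$. Now choose $f$ of mean zero with $\|f\|=1$ and $\cE(f)=\lambda$. By Proposition~\ref{prop:sector},
\[
1-(f,f_t)_\pi=-\int_0^t(f,Gf_s)_\pi\,ds\le C\sqrt\lambda\int_0^t\sqrt{\cE(f_s)}\,ds\le C\sqrt{\frac{\lambda t}{2\delta}} .
\]
So $\|f_t\|\ge1/2$ for $t\le\delta/(2C^2\lambda)$, which gives the lower bound.

Finally, $e^{tG}-\Pi$ has norm at most $2\bar\Delta(t)$ on $L^\infty$ and at most $2$ on $L^1(\pi)$. By interpolation its norm on $L^2(\pi)$ is at most $2\sqrt{\bar\Delta(t)}$. Submultiplicativity \cite[Chapter 4]{LevinPeres} gives $\bar\Delta(5\tmix)\le2^{-5}$. Since $2\cdot2^{-5/2}<1/e$, we obtain $\trel(G)\le5\tmix(G)$.
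\end{proof}

\subsection{Critical slowing down}
Consider the ferromagnetic Ising model in zero field, that is, $S=\{-1,1\}$, $u_x=1$ and $w_{xy}(s,s')=e^{\beta ss'}$ with $\beta>0$. Let $\chi_L=\sum_x(\eta_0,\eta_x)_\pi$ be its susceptibility on the torus.

\begin{corollary}\label{cor:critical}
Fix $\beta,R,\kappa,\delta$, and for each $L$ let $G$ be a local dynamics satisfying \eqref{eq:elliptic}. Then $\trel(G)/\trel(G_0)$ stays between two positive constants as $L\to\infty$. In particular, at the critical point $\beta_c$ the two dynamics have the same dynamic critical exponent, whether it is defined as the upper or the lower limit of $\log\trel/\log L$. Moreover $\trel(G)\ge\delta\chi_L/C$, and at $\beta_c$ this is at least $\delta L/C$.
\end{corollary}

\begin{proof}
The first statements follow from Theorem~\ref{thm:relaxation}. The magnetization $f=\sum_x\eta_x$ has $\cE(f)\le L^d$ and $\Var f=L^d\chi_L$, so $1/\lambda\ge\chi_L$. At $\beta_c$, in any box with free boundary, the correlations between the centre and the boundary sites sum to at least a positive constant depending only on $d$ \cite{DCT}. By Griffiths' inequality, correlations on the torus are at least as large. Summing over the radii below $L/2$ gives $\chi_L\ge L/C$.
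\end{proof}

\section{The planar Ising model}
\label{sec:planar}

Let $d=2$, and let $\pi$ be the ferromagnetic Ising model in zero field. Proposition~\ref{prop:rigidity} now fails, as Remark~\ref{rem:kunsch} will show. However, the conserved quantities that appear are incompatible with symmetry. Let $\mathcal G$ be the group generated by the translations, the inversion $x\mapsto-x$ and the spin flip $\eta\mapsto-\eta$. A family $(\Gamma_x)$ is \emph{symmetric} if each $g\in\mathcal G$ maps $\Gamma_x$ to $\Gamma_{gx}$, where the spin flip fixes all sites. The following proposition is proved in Appendix~\ref{app:planar}.

\begin{proposition}\label{prop:planar}
Let $(\Gamma_x)$ be a balanced family of bounded radius, and let $L$ be large.
\begin{itemize}
\item[(i)] If the family is symmetric, its flux in direction $1$ is scalar.
\item[(ii)] If the family is supported on one line $\{x:x_1=t_1\}$, its flux in direction $2$ is scalar.
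\end{itemize}
\end{proposition}

\begin{theorem}\label{thm:planar}
Let $G$ be a local dynamics of the planar zero field Ising model that is invariant under $\mathcal G$. Then the conclusions of Theorem~\ref{thm:decomposition} and Proposition~\ref{prop:sector} hold. Under \eqref{eq:elliptic}, so do those of Theorems~\ref{thm:variance} and~\ref{thm:relaxation} and of Corollary~\ref{cor:critical}. At $\beta_c$,
\[
\min\{\trel(G),\tmix(G)\}\ge\frac{\delta}{C}\,L^{7/4}.
\]
\end{theorem}

\begin{proof}
Replace $G_x$ by the average of $g\,G_{g^{-1}x}$ over $g\in\mathcal G$. This preserves the sum, the range and the bound on the rates, and makes the family $(\Gamma_x)$ symmetric. The proof of Theorem~\ref{thm:decomposition} now goes through, with Proposition~\ref{prop:planar}\,(i) in the first step and (ii) in the second. The arguments of Section~\ref{sec:limits} then apply unchanged. The last claim follows from the bound $1/\lambda\ge L^{7/4}/C$ for critical Glauber dynamics on the planar torus \cite{LubetzkySly}.
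\end{proof}

\begin{remark}\label{rem:kunsch}
In the dynamics of \cite{Kunsch,GodrecheBray}, the spin at $x$ flips at rate $\exp(-2\beta\eta_x(\eta_{x+e_1}+\eta_{x+e_2}))$. A direct computation gives
\[
H_t=\sinh2\beta\sum_{x\in\Lambda_t}\bigl(\sinh2\beta\;\eta_{x+e_1}\eta_{x+e_2}-\cosh2\beta\;\eta_x\eta_{x+e_1}\bigr).
\]
This is a non-constant function of the layers $t$ and $t+1$. It equals $\Psi_t(Q_t)$, so $Q_t$ is not scalar. Thus inversion symmetry cannot be dropped from Proposition~\ref{prop:planar}\,(i).
\end{remark}

\section{Discussion}
\label{sec:discussion}

For nearest neighbour models in three or more dimensions, finite range vorticity is worth at most a constant factor. The reason is a property of the target distribution alone. A vorticity that is not made of local pieces would give a conserved quantity of the transfer matrices, and there is none. The constant produced by the proof grows quickly with the range, so the results do not rule out gains that matter in practice.

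The hypotheses show where a larger gain must be sought. By Theorem~\ref{thm:relaxation} and Remark~\ref{rem:labels}, a dynamics with bounded local rates, with or without independent local labels, gains at most a factor $C/\delta$. To lower the exponent one must let $\delta$ tend to zero, as is done with the refreshment rate of a lifted chain, or allow non-local ingredients such as cluster moves or a single global direction variable. We prove nothing about dynamics that violate \eqref{eq:elliptic} for every $\delta>0$, beyond Theorem~\ref{thm:decomposition} and Proposition~\ref{prop:sector}.

In the plane our answer is incomplete. It does not cover dynamics that break the symmetry group $\mathcal G$, such as the one in Remark~\ref{rem:kunsch}, and we do not know whether these can change the exponent. Other planar models, non-periodic boundary conditions and interactions of longer range also remain to be studied.

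\appendix

\section{Proof of Proposition~\ref{prop:rigidity}}
\label{app:rigidity}

The method of examining the widest terms of a conserved quantity is due to Shiraishi \cite{Shiraishi}. It was applied in higher dimensions by Chiba \cite{Chiba} and by Shiraishi and Tasaki \cite{ShiraishiTasaki}. Those papers treat commutators with a quantum Hamiltonian. Here we need conjugation by a sequence of inhomogeneous transfer matrices, and give a separate argument.

Put $Q_t^-=D_t^{1/2}Q_tD_t^{-1/2}$ and $Q_t^+=D_t^{-1/2}Q_tD_t^{1/2}$. Then
\begin{equation}\label{eq:halfsteps}
Q_t^+=D_t^{-1}Q_t^-D_t,\qquad Q_{t+1}^-=M_t^{-1}Q_t^+M_t+\text{a scalar matrix}.
\end{equation}
We will use the following fact, for an invertible matrix $M$ with positive entries:
\begin{equation}\label{eq:diagonal}
\text{if $Y$ and $\widetilde Y$ are diagonal and $MY=\widetilde YM$, then $Y=\widetilde Y$ is scalar.}
\end{equation}
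Indeed, comparing entries shows that every diagonal entry of $Y$ equals every diagonal entry of $\widetilde Y$.

Each matrix $Q$ on a layer has a unique expansion $Q=\sum_UQ_U$, where $Q_U$ acts on $U$ and has zero partial trace over each site of $U$. A non-empty set $U$ \emph{occurs} in $Q$ if $Q_U\ne0$. Conjugation by $M_t$ respects this expansion, so the same sets occur in $Q_t^+$ and $Q_{t+1}^-$. The sets occurring in the matrices $Q_t^\pm$ have diameter at most $\rho+2$. Since $L$ is large, such a set and its bounded neighbourhoods can be lifted to $\Z^{d-1}$, and we do so without comment.

We slice the layer diagonally, into \emph{columns} $C_a=\{y:y_2+y_3=a\}$. The \emph{width} of a set is the difference between the largest and smallest values of $y_2+y_3$ on it. Its intersections with the first and last column that it meets are its \emph{left end} and \emph{right end}. The \emph{spread} of a set is the difference between the largest and smallest values of $y_2-y_3$ on it. The point of this slicing is that every site has two neighbours in each adjacent column.

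Suppose that some $Q_t$ is not scalar. Let $k$ be the largest width of a set occurring in any $Q_t^\pm$. For such a matrix $Q$, let $Q[a]$ be the sum of the terms $Q_U$ with left end in $C_a$ and right end in $C_{a+k}$.

\begin{lemma}\label{lem:growth}
Let $Q=Q_t^\pm$ and $\widetilde Q=Q_t^\mp$. Suppose that $Q[a](\sigma,\sigma')\ne0$, and that the set $\Delta=\{y:\sigma_y\ne\sigma_y'\}$ meets $C_a$. Then $\Delta$ does not meet $C_{a+k}$. Moreover, a set of width $k$ occurs in $\widetilde Q$ whose left end has larger spread than $\Delta\cap C_a$. The same holds with left and right exchanged.
\end{lemma}

\begin{proof}
Put $c=a+k$. The set $\Delta$ lies in a set occurring in $Q[a]$, so the last column $C_b$ that it meets has $a\le b\le c$. Keep $\sigma$ and $\sigma'$ fixed on the columns $a,\dots,b$, and let their common configuration $\tau$ on the other columns vary. Denote the resulting entries of $Q$ and $\widetilde Q$ by $f(\tau)$ and $\widetilde f(\tau)$. By \eqref{eq:halfsteps},
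\begin{equation}\label{eq:entries}
\widetilde f(\tau)=\phi\;e_-(\tau_{a-1})\,e_+(\tau_{b+1})\,f(\tau).
\end{equation}
Here $\tau_j$ is the restriction of $\tau$ to $C_j$, and $\phi>0$ is a constant. The function $e_-$ is a product of positive single site factors. The factor of a site $y\in C_{a-1}$ is the product of the ratios $\bigl(w_{yx}(\tau_y,\sigma_x')/w_{yx}(\tau_y,\sigma_x)\bigr)^{\pm1}$ over its neighbours $x\in\Delta$. The function $e_+$ is analogous.

Let $x^+$ and $x^-$ maximize and minimize $y_2-y_3$ on $\Delta\cap C_a$, and put $y^+=x^+-e_3$ and $y^-=x^--e_2$. The only neighbour of $y^\pm$ in $\Delta$ is $x^\pm$. Two distinct columns of an invertible matrix are not proportional, so the factors of $e_-$ at $y^+$ and $y^-$ are both non-constant. In the same way, $e_+$ is not constant.

Only sets $U\supset\Delta$ contribute to $f$ and $\widetilde f$, and all of them have width at most $k$. If $b=c$, then $f$ and $\widetilde f$ are both constant and $f\ne0$, which contradicts \eqref{eq:entries}. So $b<c$, which is the first claim.

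A set $U\supset\Delta$ that meets $C_c$ has its left end in $C_a$. Let $Ef$ be the uniform average of $f$ over $\tau_c$. Then $f-Ef$ is the entry of $Q[a]$. It is not identically zero, and it does not depend on $\tau_{a-1}$. Likewise $\widetilde f-E\widetilde f$ does not depend on $\tau_{a-1}$. If $b+1<c$, then \eqref{eq:entries} gives $\widetilde f-E\widetilde f=\phi\,e_-e_+(f-Ef)$, which is impossible since $e_-$ is not constant. So $b+1=c$.

Every contributing set now lies in the columns $a-1,\dots,b$ or in the columns $a,\dots,c$. Hence
\[
f=g_-(\tau_{a-1})+g_+(\tau_c),\qquad \widetilde f=\widetilde g_-(\tau_{a-1})+\widetilde g_+(\tau_c),
\]
with $g_+$ not constant. Choose $\omega_1,\omega_2$ with $g_+(\omega_1)\ne g_+(\omega_2)$. Divide \eqref{eq:entries} by $e_+$ and subtract the values at $\tau_c=\omega_1$ and $\tau_c=\omega_2$. This gives
\[
\phi\,\bigl(g_+(\omega_1)-g_+(\omega_2)\bigr)\,e_-=\Bigl(\frac1{e_+(\omega_1)}-\frac1{e_+(\omega_2)}\Bigr)\widetilde g_-+\text{constant}.
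\]
Therefore $\widetilde g_-$ is a non-zero multiple of $e_-$, plus a constant. In particular $\widetilde f$ has a non-zero mixed difference in the spins at $y^+$ and $y^-$. So some set containing $\Delta\cup\{y^+,y^-\}$ occurs in $\widetilde Q$. Its width is at least $b-(a-1)=k$, hence equal to $k$. Its left end contains $y^+$ and $y^-$, so its spread exceeds that of $\Delta\cap C_a$ by at least two.

The statement for right ends follows by the reflection $y\mapsto-y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigidity}]
Among all sets of width $k$ occurring in the matrices $Q_t^\pm$, choose a set $U$ and one of its ends so that the spread $m$ of this end is maximal. By symmetry we may assume that it is the left end, and that it lies in $C_a$. Let $x^+$ and $x^-$ maximize and minimize $y_2-y_3$ on this end. For some $t$, the set $U$ occurs in both
\[
P=Q_t^+[a]\qquad\text{and}\qquad\widetilde P=Q_{t+1}^-[a]=M_t^{-1}PM_t .
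\]
If $k=0$, Lemma~\ref{lem:growth} shows that $P$ and $\widetilde P$ are diagonal. Then $P$ is scalar by \eqref{eq:diagonal}, a contradiction. So $k\ge1$.

For either end column, let $\mathcal A$ be the space of traceless matrices on that column, $\mathcal D\subset\mathcal A$ the diagonal ones, and $\mathcal D^*=M_t\mathcal DM_t^{-1}$. By \eqref{eq:diagonal}, $\mathcal D\cap\mathcal D^*=\{0\}$. Let $\mathcal B$ be the space of all matrices on the columns in between, so that $P\in\mathcal A\otimes\mathcal B\otimes\mathcal A$. By Lemma~\ref{lem:growth}, no non-zero entry of $P$ or $\widetilde P$ changes both end columns. Hence $P$ belongs to both
\[
\mathcal D\otimes\mathcal B\otimes\mathcal A+\mathcal A\otimes\mathcal B\otimes\mathcal D
\qquad\text{and}\qquad
\mathcal D^*\otimes\mathcal B\otimes\mathcal A+\mathcal A\otimes\mathcal B\otimes\mathcal D^* .
\]
Writing $\mathcal A$ as the direct sum of $\mathcal D$, $\mathcal D^*$ and a complement, and comparing blocks, we obtain
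\[
P=P_1+P_2,\qquad P_1\in\mathcal D\otimes\mathcal B\otimes\mathcal D^*,\quad P_2\in\mathcal D^*\otimes\mathcal B\otimes\mathcal D .
\]
The set $U$ occurs in $P_1$ or in $P_2$.

Suppose that it occurs in $P_2$. Let $O_x$ be the linear map that deletes all entries $(\sigma,\sigma')$ with $\sigma_x=\sigma_x'$. At a site $x\in C_a$, the tensor factor of $P_2$ lies in the space of matrices $wYw^{-1}$ with $Y$ diagonal, where $w$ is the factor of $M_t$ at $x$. By \eqref{eq:diagonal}, the kernel of $O_x$ on this space consists of the scalar matrices. The part of $P_2$ that is traceless at both $x^+$ and $x^-$ is non-zero, so $O_{x^+}O_{x^-}P_2\ne0$. Since $O_{x^+}P_1=0$, the matrix $P$ has a non-zero entry that changes both $x^+$ and $x^-$.

If $U$ occurs in $P_1$, the same argument applies to $\widetilde P=M_t^{-1}P_1M_t+M_t^{-1}P_2M_t$. The left factor of the first term lies in $M_t^{-1}\mathcal DM_t$, and that of the second term is diagonal. So $\widetilde P$ has a non-zero entry that changes both $x^+$ and $x^-$.

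In either case, Lemma~\ref{lem:growth} produces an occurring set of width $k$ with an end of spread larger than $m$. This contradicts the choice of $m$.
\end{proof}

\section{Proof of Proposition~\ref{prop:planar}}
\label{app:planar}

A layer is now a ring. For part (i) we use the free fermion form of the Ising transfer matrix \cite{Kaufman,SML}.

\begin{proof}[Proof of Proposition~\ref{prop:planar}\,(i)]
By translation invariance, $T_t=T$ and $Q_t$ do not depend on $t$. Let $Q$ be the traceless part of $Q_0$. It is invariant under translations of the ring and commutes with the spin flip. By Lemma~\ref{lem:flux}, $T^{-1}QT-Q$ is scalar, and it vanishes because its trace does.

Let $\iota$ denote the action of the inversion on functions. Then $\iota A_t=A_{-t}$, and \eqref{eq:partialsums} gives $\iota H_0=-H_{-1}$. Hence $H_0+\iota H_0-A_0$ is constant. Let $\theta$ be transposition composed with the reflection $j\mapsto-j$ of the ring. It reverses products and fixes $T$, so \eqref{eq:product} gives $\Phi_0(\iota f)=\theta\Phi_0(f)$. Since $\Phi_0(A_0)=0$, we have shown that
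\begin{equation}\label{eq:symmetries}
T^{-1}QT=Q,\qquad\theta Q=-Q .
\end{equation}
All terms involved have bounded diameter and $L$ is large. So these identities hold, coefficient by coefficient, for the corresponding formal sums on $\Z$. We show that they force $Q=0$.

Let $X_j$ flip the spin at $j$, and let $Z_j$ multiply by it. The local matrices commuting with the spin flip are generated by the $X_j$ and $Z_jZ_{j+1}$. The Jordan--Wigner transformation identifies them with the even part of the complex Clifford algebra with relations $\gamma_j\gamma_l+\gamma_l\gamma_j=2\delta_{jl}$, $j,l\in\Z$, through
\[
X_j=i\gamma_{2j}\gamma_{2j+1},\qquad Z_jZ_{j+1}=i\gamma_{2j+1}\gamma_{2j+2}.
\]
Under this identification $\theta$ is the product-reversing map induced by $\gamma_j\mapsto\gamma_{1-j}$.

We have $D=\exp(\beta\sum Z_jZ_{j+1})$ and $M\propto\exp(\beta^*\sum X_j)$, where $\sinh2\beta\sinh2\beta^*=1$. Conjugation by $\exp(i\alpha\gamma_j\gamma_{j+1})$ sends $\gamma_j$ to $\cosh2\alpha\,\gamma_j+i\sinh2\alpha\,\gamma_{j+1}$ and $\gamma_{j+1}$ to $\cosh2\alpha\,\gamma_{j+1}-i\sinh2\alpha\,\gamma_j$, and fixes the other generators. So conjugation by $T$ acts on the generators by a banded orthogonal matrix $W$ that commutes with the shift by two. Represent $\gamma_{2j}$ and $\gamma_{2j+1}$ by $e^{ijp}$ times the two unit vectors of $\C^2$. The Fourier symbol of $W$ is then
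\[
W(p)=e^{\beta J(p)}e^{-2\beta^*J(0)}e^{\beta J(p)},\qquad J(p)=\begin{pmatrix}0&ie^{ip}\\-ie^{-ip}&0\end{pmatrix}.
\]
This matrix is positive definite with determinant one. Computing its trace shows that its eigenvalues are $e^{\pm\epsilon(p)}$, where
\[
\cosh\epsilon(p)=\cosh2\beta\cosh2\beta^*-\cos p .
\]
For $p\notin2\pi\Z$, the function $\epsilon$ is positive and analytic. It is not affine on any interval, since otherwise the last identity would hold on all of $\R$ with an affine $\epsilon$.

Orthogonal maps of the generators, and $\theta$, preserve the degree of antisymmetrized monomials. So we may assume that
\[
Q=\sum F(j_1,\dots,j_n)\,\gamma_{j_1}\cdots\gamma_{j_n},
\]
where $n\ge2$ is even, and $F$ is antisymmetric, of finite range, and invariant under the simultaneous shift by two.

Suppose that $n\ge4$. The Fourier transform of $F$ is a trigonometric polynomial $\widehat F$ on the set $p_1+\dots+p_n=0$, with values in $(\C^2)^{\otimes n}$. By \eqref{eq:symmetries}, its values are fixed by $W(p_1)\otimes\dots\otimes W(p_n)$. If $\widehat F\ne0$, then for some choice of signs $\sum_j\pm\epsilon(p_j)=0$ on a set of positive measure, and by analyticity on an open set. Put $p_n=-p_1-\dots-p_{n-1}$ and differentiate in $p_1$ and then in $p_2$. This gives $\epsilon''=0$ on an interval, a contradiction. So $F=0$.

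Suppose that $n=2$. Then $\theta Q=-Q$ means that $F(j,l)=-F(1-l,1-j)$. The pair $(1-l,1-j)$ is the shift of $(j,l)$ by $1-j-l$. Hence $F(j,l)=0$ if $j+l$ is odd, and $F(j+1,l+1)=-F(j,l)$ if $j+l$ is even. The symbol of the matrix $F$ is therefore $g(p)\Sigma$, with $g$ a trigonometric polynomial and $\Sigma=\diag(1,-1)$. The first identity in \eqref{eq:symmetries} says that $WFW'=F$, so $F$ commutes with $W$. On the other hand, $\Sigma$ anticommutes with $J(p)$, so $\Sigma W(p)\Sigma=W(p)^{-1}$. This differs from $W(p)$ when $\epsilon(p)>0$. Thus $g=0$, and again $F=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:planar}\,(ii)]
We use the notation of Appendix~\ref{app:rigidity}, for the transfer matrices in direction $2$. The functions $h_y$ vanish unless $y_1=t_1$. Hence all matrices $Q_t^\pm$ act on one fixed arc of bounded length. Suppose that they are not all scalar, and let $a$ be the leftmost site that belongs to a set occurring in one of them.

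Suppose that $Q_t^\pm(\sigma,\sigma')\ne0$ with $\sigma_a\ne\sigma_a'$. Varying the common spin of $\sigma$ and $\sigma'$ at $a-1$ does not change this entry. By \eqref{eq:halfsteps} it does change the corresponding entry of $Q_t^\mp$, contrary to the choice of $a$. So for every $t$, both $Q_t^+$ and $M_t^{-1}Q_t^+M_t$ are diagonal in the tensor factor at $a$. By \eqref{eq:diagonal} they are scalar in this factor. Then $a$ belongs to no occurring set, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bierkens} J. Bierkens, Non-reversible Metropolis-Hastings, \emph{Stat. Comput.} 26 (2016), 1213--1228; arXiv:1401.8087.

\bibitem{Chatterjee} S. Chatterjee, Spectral gap of nonreversible Markov chains, \emph{Ann. Appl. Probab.} 35 (2025), 2644--2677.

\bibitem{CLP} F. Chen, L. Lov\'asz and I. Pak, Lifting Markov chains to speed up mixing, \emph{Proc. 31st ACM STOC} (1999), 275--281.

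\bibitem{ChenHwang} T.-L. Chen and C.-R. Hwang, Accelerating reversible Markov chains, \emph{Statist. Probab. Lett.} 83 (2013), 1956--1962.

\bibitem{Chiba} Y. Chiba, Proof of absence of local conserved quantities in two- and higher-dimensional quantum Ising models, \emph{Phys. Rev. B} 111 (2025), 195130.

\bibitem{DeCarloGabrielli} L. De Carlo and D. Gabrielli, Gibbsian stationary non-equilibrium states, \emph{J. Stat. Phys.} 168 (2017); arXiv:1703.02418.

\bibitem{DHN} P. Diaconis, S. Holmes and R. M. Neal, Analysis of a nonreversible Markov chain sampler, \emph{Ann. Appl. Probab.} 10 (2000), 726--752.

\bibitem{DCT} H. Duminil-Copin and V. Tassion, A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model, \emph{Comm. Math. Phys.} 343 (2016), 725--745.

\bibitem{EberleLoerler} A. Eberle and F. L\"orler, Relaxation times of non-reversible Markov processes, arXiv:2607.10801 (2026).

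\bibitem{FernandesWeigel} H. C. M. Fernandes and M. Weigel, Non-reversible Monte Carlo simulations of spin models, \emph{Comput. Phys. Commun.} 182 (2011), 1856--1859.

\bibitem{Godreche} C. Godr\`eche, Rates for irreversible Gibbsian Ising models, \emph{J. Stat. Mech.} (2013), P05011; arXiv:1302.5279.

\bibitem{GodrecheBray} C. Godr\`eche and A. J. Bray, Nonequilibrium stationary states and phase transitions in directed Ising models, \emph{J. Stat. Mech.} (2009), P12016.

\bibitem{Grinstein} G. Grinstein, C. Jayaprakash and Y. He, Statistical mechanics of probabilistic cellular automata, \emph{Phys. Rev. Lett.} 55 (1985), 2527--2530.

\bibitem{Kaufman} B. Kaufman, Crystal statistics II. Partition function evaluated by spinor analysis, \emph{Phys. Rev.} 76 (1949), 1232--1243.

\bibitem{KLO} T. Komorowski, C. Landim and S. Olla, \emph{Fluctuations in Markov Processes}, Springer, 2012.

\bibitem{Kunsch} H. K\"unsch, Non reversible stationary measures for infinite interacting particle systems, \emph{Z. Wahrsch. Verw. Gebiete} 66 (1984), 407--424.

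\bibitem{LevinPeres} D. A. Levin and Y. Peres, \emph{Markov Chains and Mixing Times}, 2nd ed., American Mathematical Society, 2017.

\bibitem{LubetzkySly} E. Lubetzky and A. Sly, Critical Ising on the square lattice mixes in polynomial time, \emph{Comm. Math. Phys.} 313 (2012), 815--836.

\bibitem{Masaoka} R. Masaoka, T. Soejima and H. Watanabe, Rigorous lower bound of the dynamical critical exponent of the Ising model, \emph{J. Stat. Phys.} 192 (2025).

\bibitem{SML} T. D. Schultz, D. C. Mattis and E. H. Lieb, Two-dimensional Ising model as a soluble problem of many fermions, \emph{Rev. Mod. Phys.} 36 (1964), 856--871.

\bibitem{Shiraishi} N. Shiraishi, Proof of the absence of local conserved quantities in the XYZ chain with a magnetic field, \emph{Europhys. Lett.} 128 (2019), 17002.

\bibitem{ShiraishiTasaki} N. Shiraishi and H. Tasaki, The $S=\frac12$ XY and XYZ models on the two or higher dimensional hypercubic lattice do not possess nontrivial local conserved quantities, arXiv:2412.18504 (2024).

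\bibitem{Sun} Y. Sun, F. Gomez and J. Schmidhuber, Improving the asymptotic performance of Markov chain Monte-Carlo by inserting vortices, \emph{Advances in Neural Information Processing Systems} 23 (2010).

\bibitem{SuwaTodo} H. Suwa and S. Todo, Markov chain Monte Carlo method without detailed balance, \emph{Phys. Rev. Lett.} 105 (2010), 120603.

\bibitem{Turitsyn} K. S. Turitsyn, M. Chertkov and M. Vucelja, Irreversible Monte Carlo algorithms for efficient sampling, \emph{Physica D} 240 (2011), 410--414.

\bibitem{Varadhan} S. R. S. Varadhan, Self diffusion of a tagged particle in equilibrium for asymmetric mean zero random walk with simple exclusion, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 31 (1995), 273--285.

\end{thebibliography}

\end{document}
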